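\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\newtheorem*{thmIII}{Theorem III}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{setting}{Setting}[section]
\newtheorem{fact}{Fact}[section]

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Int}{\mathrm{Int}\,}
\newcommand{\id}{\mathrm{id}}
\newcommand{\frag}{\mathrm{frag}}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Two commutators suffice]{Diffeomorphism groups in dimension at least three: two commutators suffice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be any manifold of dimension $n\ge 3$, compact or not, and let $1\le r\le\infty$, $r\ne n+1$. We prove that each element of $\Diff^r(M)_0$ or $\Diff^r_c(M)_0$ is a product of two commutators in the same group. If $M$ is connected, the first group is bounded and the second is uniformly simple. These results include dimension four.
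\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

Let $M$ be a separable metrizable $C^\infty$ $n$-manifold without boundary. We write $\Diff^r(M)_0$ for the group of time-one maps of $C^r$ isotopies starting at the identity, and $\Diff^r_c(M)_0$ for the subgroup given by isotopies with compact support. For a compact manifold with boundary we put $\Diff^r(M,\partial)_0=\Diff^r_c(\Int M)_0$. By the work of Herman \cite{He}, Thurston \cite{Th}, Mather \cite{Ma} and Epstein \cite{Ep}, $\Diff^r_c(M)_0$ is perfect when $r\neq n+1$, and it is simple if moreover $M$ is connected.

These properties have quantitative forms. For a group $G$, let $cld\,G$ be the least $l\le\infty$ such that each element is a product of $l$ commutators. Let $\nu(G)$ be the least $l\le\infty$ such that, for every $g\ne e$, each element is a product of at most $l$ conjugates of $g^{\pm1}$. The group is \emph{uniformly perfect} if $cld\,G<\infty$, \emph{uniformly simple} if $\nu(G)<\infty$, and \emph{bounded} if it carries no unbounded conjugation-invariant norm.

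Burago, Ivanov and Polterovich \cite{BIP} and Tsuboi \cite{T1,T2,T3} established these properties for closed manifolds of dimension other than two and four. Fukui, Rybicki and Yagasaki \cite{FRY} sharpened the estimates and extended them to manifolds with boundary and to open manifolds. The best general bounds known to us are the following.

\begin{thmA}[\cite{BIP,T1,T3,FRY}] Suppose $1\le r\le\infty$, $r\ne n+1$.
\begin{enumerate}
\item If $n$ is odd, then $cld\,\Diff^r_c(M)_0\le4$ and $cld\,\Diff^r(M)_0\le8$.
\item If $n=2m$ and $M$ has a handle decomposition with no $m$-handle, then $cld\,\Diff^r_c(M)_0\le3$ and $cld\,\Diff^r(M)_0\le6$.
\item If $n=2m\ge6$ and $M$ is compact, with a triangulation having $l$ $m$-simplices not contained in $\partial M$, then $cld\,\Diff^r(M,\partial)_0\le 2l+7$.
\end{enumerate}
\end{thmA}

For open manifolds of even dimension $\ge6$, further finite bounds are given in \cite{FRY} under extra hypotheses, for instance for covering spaces of closed manifolds and for certain infinite sums. Three questions remained: the case of dimension four, the case of a general open manifold of even dimension, and whether the bound must depend on $M$. We answer all three.

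\begin{thmI} Suppose $n\ge3$ and $1\le r\le\infty$, $r\ne n+1$.
\begin{enumerate}
\item If $M$ is any $n$-manifold without boundary, then
\[ cld\,\Diff^r(M)_0\le2\quad\text{and}\quad cld\,\Diff^r_c(M)_0\le2 .\]
\item If $M$ is a compact $n$-manifold, possibly with boundary, then $cld\,\Diff^r(M,\partial)_0\le2$.
\end{enumerate}
\end{thmI}

Dimension two has to be excluded. Bowden, Hensel and Webb \cite{BHW} showed that uniform perfectness fails for closed orientable surfaces of positive genus; see \cite{Bo} for the projective plane and the M\"obius band. The constant $2$ is the one known for $\Diff^r_c(\R^n)_0$ \cite{BIP,T1}. We do not decide whether it can be lowered to $1$. That question is listed as open even for the circle \cite{NY}.

For closed connected $M$, let $\beta(M)$ be the least number of balls whose interiors cover $M$. Let $\frag(f)$ be the least number of factors needed to write $f$ as a product of time-one maps of isotopies, each supported in the interior of a ball.

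\begin{thmII} Suppose $M$ is a connected $n$-manifold without boundary, $n\ge3$ and $1\le r\le\infty$, $r\ne n+1$.
\begin{enumerate}
\item $\Diff^r_c(M)_0$ is uniformly simple, and $\nu(\Diff^r_c(M)_0)\le48n+60$.
\item $\Diff^r(M)_0$ is bounded.
\item If $M$ is closed, then $\beta(M)\le\sup_f\frag(f)\le6\beta(M)+3$.
\end{enumerate}
\end{thmII}

Linear growth in (1) is unavoidable, since $\nu\ge n+1$ for the $n$-torus (Section 6). We have not optimized the constants; for odd $n$ a smaller one than that in (1) is given in \cite{FRY}.

Both theorems rest on the following factorization. Dual pairs are defined in Section 2.3.

\begin{thmIII} Under the hypotheses of Theorem II, each element of $\Diff^r(M)_0$ is a product $f_1f_2f_3$, where $f_i$ is isotopic to the identity rel a neighborhood of the $\lfloor n/2\rfloor$-dimensional member of some dual pair of skeleta. The same holds in $\Diff^r_c(M)_0$, with compactly supported isotopies.
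\end{thmIII}

The use of dual skeleta and of displacement comes from \cite{BIP,T1,T3}, and the splitting of an isotopy of an open manifold into two families of compact pieces comes from \cite{FRY}. The even-dimensional arguments in \cite{T3,FRY} cancel intersections of middle-dimensional cells by the Whitney trick, which needs $n\ge6$. We do not cancel them. We reorder a generic isotopy so that all finger moves precede all Whitney moves, as Quinn does in his work on pseudo-isotopies of $4$-manifolds \cite{Q}. We then push all these moves off a third skeleton. This needs only general position for arcs. To pass from three factors to two commutators, we compare the conjugacy classes of $f\alpha$ and $\alpha$ for a strongly contracting $\alpha$. A comparison of this kind underlies Tsuboi's theorem on homeomorphisms of spheres \cite{T4}.

Section 2 collects notation and standard tools. Section 3 contains the estimates on commutator length, and Section 4 the argument with finger moves. Theorems III and I are proved in Section 5, and Theorem II in Section 6.

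\section{Preliminaries}

\subsection{Notations}

Theorem I can be proved on each component separately, and its part (2) is a case of part (1). So from now on $M$ is connected and without boundary, $n\ge3$ and $r\ne n+1$. The letter $G$ denotes either $\Diff^r(M)_0$ or $\Diff^r_c(M)_0$. In the second case, the \emph{compact support case}, all isotopies defining elements of $G$ have compact support.

The support of an isotopy is a closed subset of $M$. For a closed set $C$, let $G_C$ be the group of time-one maps of isotopies whose support misses $C$. For an open set $O$, let $G(O)=G_{M-O}$. A superscript $\infty$ indicates that the isotopies are smooth. We write
\[ a^g=gag^{-1},\qquad [a,b]=aba^{-1}b^{-1},\]
and $a\sim b$ if $a,b$ are conjugate in $G$. Thus $(G_C)^g=G_{g(C)}$.

A \emph{ball} is a $C^r$ embedded closed $n$-ball. A family of closed sets is \emph{discrete} if it is disjoint and locally finite in $M$. A \emph{polyhedron} is a subcomplex of a smooth triangulation of $M$. A closed set is \emph{thin} if it is a countable union of $C^1$ submanifolds of dimension $\le n-2$.

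Smallness refers to the strong $C^1$ topology. When we put a smooth object in general position with respect to a $C^1$ one, their dimensions add up to at most $n$, so Sard's theorem applies.

\subsection{Factorization of isotopies}

\begin{fact}\label{facts} \mbox{}
\begin{enumerate}
\item (\cite{Th,Ma}) The time-one map of a $C^r$ isotopy with compact support in an open set $O$ is a finite product of commutators $[a,b]$, where $a,b\in G(\Int B)$ for some ball $B\subset O$.
\item Given a finite open cover $O_1,\dots,O_l$ of $M$, each sufficiently small element of $G$ lies in $G(O_1)\cdots G(O_l)$. Also, for each $f\in G$ there is $\bar f\in G^\infty$ with $\bar f^{-1}f$ arbitrarily small.
\item Suppose the members of a discrete family of balls in an open set $\Omega$ are joined to prescribed open sets by a locally finite family of paths in $\Omega$. Then an isotopy supported in $\Omega$ carries each ball into its open set. Likewise, points can be carried exactly to the other ends of such paths, if all the endpoints are distinct. For finite families the isotopy has compact support.
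\end{enumerate}
\end{fact}

For (2), multiply $\exp^{-1}$ of the small element by the partial sums of a partition of unity, and use smooth approximation of isotopies. For (3), shrink the balls, make the paths into disjoint arcs ($n\ge3$), and push along them.

\begin{lem}[cf.\ {\cite[Section 2.5]{FRY}}]\label{split} \mbox{}
\begin{enumerate}
\item Each $f\in G^\infty_C$ is a product $f'f''$ with $f'\in G^\infty(\bigcup_j O_j')$ and $f''\in G^\infty(\bigcup_j O_j'')$. Here each of $\{O'_j\}$, $\{O''_j\}$ is a locally finite family of disjoint relatively compact open subsets of $M$ missing $C$.
\item Suppose $\xi\in G(O)$. There are balls $B_l$, commutators $c_l$ of $G(\Int B_l)$ $(l\ge1)$ and a locally finite family of closed sets $W_l\subset O$ $(l\ge0)$ with the following properties: $B_{l+1}\subset W_l$, and $\xi_l:=\xi(c_l\cdots c_1)^{-1}$ is the time-one map of an isotopy supported in $W_l$. In the compact support case the $W_l$ are compact, and the sequence terminates with $\xi_l=\id$.
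\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $F$ be an isotopy for $f$. Choose compact shells that cut $M$ into relatively compact pieces and are so far apart that their tracks under $F$ form a discrete family. Cut off the vector field of $F$ outside disjoint neighborhoods of the tracks, obtaining an isotopy $H$. Then $F=H\cdot(H^{-1}F)$, and $H^{-1}F$ is stationary near the shells.

(2) Exhaust $M$ by compact sets $\emptyset=N_0\subset N_1\subset\cdots$, and let $F^0$ be an isotopy for $\xi$. Suppose $F^j$ is supported in $O-N_j$. The isotopy extension theorem gives $F^j=F^{j+1}H^j$, where $F^{j+1}$ is supported in $O-N_{j+1}$ and $H^j$ has compact support in $O-N_j$. Expand the time-one maps of $H^0,H^1,\dots$ in turn by Fact \ref{facts}(1).
\end{proof}

\subsection{Dual pairs of skeleta}

Put $m=\lfloor n/2\rfloor$ and $k=n-1-m$. Then $2k<n$ and $1\le m\le n-2$. A \emph{dual pair} $(K,Q)$ consists either of the $k$-skeleton of a smooth triangulation and the $m$-skeleton of the dual cell decomposition, or of the dual $k$-skeleton and the $m$-skeleton. In the barycentric subdivision, $K$ and $Q$ are disjoint full subcomplexes which together contain all vertices. The set $Q$ is connected and is a union of $m$-simplices. Smooth diffeomorphisms carry dual pairs to dual pairs.

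\begin{lem}\label{cyl} Suppose $(K,Q)$ is a dual pair. There is a diffeomorphism $M-(K\cup Q)\cong\Sigma\times\R$, with coordinates $(\omega,t)$, such that:
\begin{enumerate}
\item[(i)] as $a$ ranges over the continuous functions on $\Sigma$, the sets $K\cup\{t<a\}$ form a basis of open neighborhoods of $K$, and the sets $Q\cup\{t>a\}$ form one of $Q$;
\item[(ii)] the lines $\{\omega\}\times\R$ over a compact subset of $\Sigma$ lie in a compact subset of $M$, and the lines meeting a compact subset of $M$ lie over a compact subset of $\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\lambda,\rho$ be the functions which are affine on the simplices of the subdivision and have the following values: $\lambda=0$ on $K$, $\lambda=1$ on $Q$, and $\rho$ at a vertex is its edge distance from a base vertex. Then $\rho$ is proper.

A point outside $K\cup Q$ lies on a segment joining the $K$-face of its carrier simplex to the $Q$-face. The velocity of this segment satisfies $d\lambda=1$ and $|d\rho|\le1$ in every $n$-simplex containing the point. Extend these vectors locally and patch them by a partition of unity. This gives a smooth vector field on $M-(K\cup Q)$ with $1/2<d\lambda<2$ and $|d\rho|<2$ on each closed $n$-simplex.

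A maximal trajectory therefore exists for time at most $2$, and $\rho$ varies on it by at most $4$. So it stays in a compact subset of $M$, and $\lambda$ increases strictly from $0$ to $1$ along it. After rescaling the field to be complete, we obtain a free proper $\R$-action. Its orbit space $\Sigma$ is homeomorphic to $\lambda^{-1}(1/2)$, and the principal bundle is trivial. The bound on $\rho$ gives (ii). Property (i) follows from (ii), because $\lambda$ tends to $0$ and $1$ as $t\to\mp\infty$, uniformly over compact subsets of $\Sigma$.
\end{proof}

\begin{lem}\label{absorb} Suppose $(K,Q)$ is a dual pair and $U\subset M-Q$ is closed in $M$. There is a closed set $U^+$ of $M$ with $U\subset U^+\subset M-Q$ and the following property. For every neighborhood $A$ of $K$, some smooth isotopy supported in $U^+$ carries $U$ into $A$. If $U$ is compact, then $U^+$ can be taken compact.
\end{lem}

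\begin{proof}
Choose smooth $a$ with $U\subset K\cup\{t\le a\}$, and put $U^+=K\cup\{t\le a+1\}$. Given $A$, choose smooth $b<a$ with $\{t\le b\}\subset A$. Push $\{t=a\}$ to $\{t=b\}$ along the lines, within $\{b-1\le t\le a+1\}$. If $U$ is compact, cut this off over a fixed compact subset of $\Sigma$.
\end{proof}

\begin{setting}\label{skel} Fix a triangulation. Let $K\subset P$ be its skeleta of dimensions $k,m$, and let $L\subset Q$ be the dual skeleta of dimensions $k,m$. Then $(K,Q)$ and $(L,P)$ are dual pairs.

If $n$ is odd, then $P=K$ and $Q=L$ are disjoint. If $n$ is even, let $Q_1\supset L$ be the $(m-1)$-skeleton of $Q$ in the barycentric subdivision. In this case we move $P$ slightly near the discrete set $P\cap Q$, keeping $K\cup L$ fixed, so that $P$ misses $Q_1$ and is transverse to $Q$.
\end{setting}

\section{Basic estimates on commutator length}

\subsection{One factor}

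The next lemma is the displacement argument of \cite{BIP,T1}, in a form that allows non-compact supports.

\begin{lem}\label{one} Suppose $(K',Q')$ is a dual pair and $\xi\in G_{Q'}$. Then
\[ \xi=[A,B]\,[\phi,h], \]
where the following hold.
\begin{enumerate}
\item $\phi,h\in G_{Q'}$, and $A,B\in G(\Int D)$ for a discrete union of balls $D$, which is finite in the compact support case.
\item There is an open neighborhood $\Omega$ of $Q'$ on which $\xi=\id$, such that $D\subset\Omega-Q'$ and the balls of $D$ are joined to $Q'$ by a locally finite family of paths in $\Omega$.
\item $\phi$ can be chosen conjugate, by a smooth diffeomorphism of $M$, to an arbitrarily small element of $G$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W$ be the support of an isotopy for $\xi$ that misses $Q'$. Since $2k<n$, there is a diffeomorphism $\eta$, fixed near $Q'$, such that $\eta(K')$ misses a neighborhood of $K'$. By Lemma \ref{absorb}, a diffeomorphism $\gamma$ fixed near $Q'$ carries $W$ into that neighborhood. Replacing $K'$ by $\gamma^{-1}\eta(K')$, we may assume $W\subset\Sigma\times\R$. After an affine change of $t$ on each line, $W\subset O:=\{0<t<1\}$. Put $\Omega=Q'\cup\{t>1\}$.

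Apply Lemma \ref{split}(2) to $\xi\in G(O)$. The projections of the $W_l$ to $\Sigma$ are locally finite. So there is a smooth function $N>0$ on $\Sigma$ with $N\ge l+1$ on the projection of $W_l$, for every $l$.

Take a bump function $\chi(t)$ equal to $1$ on $[-1,1]$, and a small positive function $\e(\omega)<1/(N+2)$. Let
\[ \phi_0(\omega,t)=(\omega,\,t+\e(\omega)\chi(t)).\]
Let $s$ be a diffeomorphism which preserves each line, is fixed near $K'\cup Q'$, and equals $(\omega,t)\mapsto(\omega,\e(\omega)t)$ on $\{0\le t\le N+1\}$. Then $\phi=s^{-1}\phi_0s$ is the translation by $1$ on $\{0\le t\le N\}$, and (3) holds. In the compact support case, cut off $\phi_0$ over a compact subset of $\Sigma$, leaving it unchanged over the projections of the $W_l$.

Define
\[ c=\prod_{l\ge1}c_l^{\,\phi^l},\qquad H=\prod_{l\ge0}\xi_l^{\,\phi^l}.\]
In both products the factor with index $l$ is supported in $\{l<t<l+1\}$, and the supports are locally finite in $M$. Thus $H\in G_{Q'}$, and $c=[A,B]$ with $D=\bigcup_l\phi^l(B_l)$.

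Since $\xi_0=\xi$ and $\xi_{l-1}^{-1}\xi_l=c_l^{-1}$, comparison slab by slab gives $(H^\phi)^{-1}H=c^{-1}\xi$. Hence $\xi=c\,[\phi,h]$ with $h=H^{-1}$. For the paths in (2), follow a line from each ball until it is close to $Q'$. They are locally finite by Lemma \ref{cyl}(ii).
\end{proof}

\subsection{Three factors}

\begin{prop}\label{three} Suppose $(K,Q_*)$, $(L,P)$ and $(K',Q')$ are dual pairs with $K\subset P$ and $L\subset Q_*$. Suppose each $m$-simplex of $Q'$ meets both $P$ and $Q_*$. If $b\in G_{Q'}$, $x\in G_{Q_*}$ and $y\in G_P$, then $f=bxy$ is a product of two commutators in $G$.
\end{prop}

\begin{proof}
(Step 1) We construct $\alpha$. Let $U\subset M-Q_*$ and $V\subset M-P$ be the supports of isotopies for $x$ and $y$. Let $U^+$ and $V^+$ be given by Lemma \ref{absorb}. Since $m+k<n$, a small perturbation of $(K',Q')$ makes $Q'$ disjoint from $K\cup L$. We still have $b\in G_{Q'}$, and the interior of each $m$-simplex $\Delta$ of $Q'$ contains distinct points $q_\Delta\notin U^+$ and $p_\Delta\notin V^+$.

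By Fact \ref{facts}(3) there is $\tau\in G_{K\cup L}$ with $\tau(q_\Delta)=p_\Delta$ for all $\Delta$. In the compact support case we use only one simplex $\Delta$, here and below.

Choose closed neighborhoods $N_K$ of $K$ and $N_L$ of $L$ which miss $Q'$ and the support of $\tau$, with $N_K\cap V^+=N_L\cap U^+=\emptyset$. Take $\gamma,\delta\in G$, supported in $U^+$ and $V^+$ respectively, with $\gamma(U)\subset N_K$ and $\delta(V)\subset N_L$. Put
\[ \alpha_0=\delta^{-1}\tau\gamma,\qquad \alpha=\alpha_0b^{-1}.\]
Then
\[ \alpha_0(U)=\gamma(U)\subset N_K,\qquad \alpha_0^{-1}(V)=\delta(V)\subset N_L,\qquad \alpha(q_\Delta)=p_\Delta .\]
So $x'=\alpha_0x\alpha_0^{-1}$ and $y'=\alpha_0^{-1}y\alpha_0$ belong to $G_{Q'}$, and $x'$ commutes with $y$. Therefore
\[ f\alpha\sim xy\alpha_0\sim y\alpha_0x=yx'\alpha_0=x'\alpha_0y'\sim y'x'\alpha b\sim\xi\alpha,\]
where $\xi:=by'x'\in G_{Q'}$.

(Step 2) We replace $\xi$ by a single commutator. Write $\xi=[A,B][\phi,h]$ as in Lemma \ref{one}. Let $E\subset\Omega-D$ be an open neighborhood of $Q'$ on which $\phi=h=\id$. Choose balls $N_\Delta$ about $q_\Delta$, so small that the $N_\Delta$ and the $\alpha(N_\Delta)$ together form a discrete family in $E$. Put $N=\bigcup N_\Delta$.

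Prolong each path of Lemma \ref{one}(2), inside a simplex of $Q'$, to some $q_\Delta$. In the compact support case, use instead that $Q'$ is connected. Reroute the paths around the balls of $\alpha(N)$. Fact \ref{facts}(3) gives $\sigma\in G(\Omega-\alpha(N))$ with $\sigma(D)\subset N$.

Since $\sigma$ commutes with $\xi$, we may replace $A,B,\phi,h$ by their conjugates under $\sigma$. Now $A,B$ are supported in $N$, while $\phi=h=\id$ on $\alpha(N)$. Thus $A^\alpha,B^\alpha$ commute with $\phi,h$, and
\[ \xi\alpha\sim[\phi,h]\,\alpha\,[A,B]=[\phi,h][A^\alpha,B^\alpha]\,\alpha=z\alpha,\qquad z:=[\phi A^\alpha,\,hB^\alpha].\]

By the two steps, $f\alpha=(z\alpha)^g$ for some $g\in G$. That is, $f=z^g[g,\alpha]$.
\end{proof}

\section{Finger moves}

All diffeomorphisms and isotopies in this section are smooth.

\begin{setting}\label{XY} \mbox{}
\begin{enumerate}
\item[(i)] $X,Y$ are polyhedra of dimensions $p,q$, with $1\le p,q\le n-2$ and $p+q\in\{n-1,n\}$.
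\item[(ii)] $X_0\subset X$ is closed and is the union of the $(p-1)$-skeleton and a countable set. The same holds for $Y_0\subset Y$ and the $(q-1)$-skeleton. We put $X^\circ=X-X_0$ and $Y^\circ=Y-Y_0$.
\item[(iii)] $C\subset M$ is closed, $\dim(X_0-C)+q\le n-2$ and $p+\dim(Y_0-C)\le n-2$.
\end{enumerate}
A \emph{position} is an element $\phi\in G^\infty_C$. It is \emph{admissible} if $\phi(X_0)\cap Y=\phi(X)\cap Y_0=\emptyset$. It is \emph{transverse} if moreover $\phi(X^\circ)$ is transverse to $Y^\circ$. We assume:
\begin{enumerate}
\item[(iv)] The identity is transverse.
\end{enumerate}
\end{setting}

The aim of this section is the following factorization.

\begin{prop}\label{main} In Setting \ref{XY}, suppose $f$ is an admissible position and $Z,Z'$ are thin sets such that
\[ Z\cap C=\emptyset,\qquad Z\cap Y\subset Y_0,\qquad Z\cap f(X)\subset f(X_0),\]
and $Z'\cap X^\circ$, $Z'\cap Y^\circ$ are nowhere dense in $X^\circ$, $Y^\circ$ respectively. Then
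\[ f=a\,x\,u\,y,\qquad a\in G^\infty_{Z\cup C},\quad x\in G^\infty_{Y\cup C},\quad u\in G^\infty_{Z'\cup C},\quad y\in G^\infty_{X\cup C}.\]
If $p+q=n-1$, one can take $u=\id$.
\end{prop}

\subsection{Equivalence of positions and finger sequences}

\begin{defn} Let $\phi,\psi$ be transverse positions, and let $O\subset M-C$ be open.
\begin{enumerate}
\item We write $\phi\approx\psi$ if $\psi=gh\phi$, where $g,h$ are time-one maps of isotopies stationary near $C$ such that:
the isotopy for $g$ preserves $Y$ and is stationary near $Y_0$, and
the isotopy for $h$ preserves $\phi(X)$ and is stationary near $\phi(X_0)$.
We write $\phi\approx_O\psi$ if both isotopies have compact support in $O$.
\item A \emph{finger chart} at $\phi$ is an open set $B\subset M-(C\cup\phi(X_0)\cup Y_0)$ with coordinates $(z,s)\colon B\cong\R^{n-1}\times\R$ in which
\[ Y\cap B=E_0\times\{0\},\qquad \phi(X)\cap B=E_1\times\{1\}\]
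for linear subspaces $E_0,E_1$.
\item A \emph{finger move} at $\phi$ is the time-one map $e$ of any isotopy with compact support in a finger chart at $\phi$, such that $e\phi$ is transverse.
\item A \emph{finger sequence} at $\phi$ in $O$ is a finite sequence $e_1,\dots,e_l$, where $e_i$ is a finger move at $e_{i-1}\cdots e_1\phi$ with chart in $O$. We denote the sequence and its product $e_l\cdots e_1$ by the same letter.
\end{enumerate}
\end{defn}

Both $\approx$ and $\approx_O$ are equivalence relations. Finger sequences can be \emph{transported} along them. Indeed, suppose $\psi=gh\phi$ as in (1) and $u$ is a finger sequence at $\phi$. Conjugating its moves and charts by $g$ gives a finger sequence $u^g$ at $\psi$, and $u^g\psi=g\,h^u\,u\phi\approx u\phi$.

We say that a thin set $Z$ is \emph{sparse} at $\phi$ if it meets $\phi(X^\circ)$ and $Y^\circ$ in nowhere dense subsets of these manifolds.

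\begin{lem}\label{thin} Suppose $e$ is a finger move at $\phi$ with chart $B$, and $Z$ is sparse at $\phi$. There is a compact smooth arc $\Gamma\subset B-Z$, meeting $\phi(X)\cup Y$ only in its endpoints, with the following property. Every neighborhood of $\Gamma$ contains the chart of a finger move $e'$ at $\phi$ with $e'\phi\approx_Be\phi$.
\end{lem}

\begin{proof}
Choose $z_0\in E_0$ and $z_1\in E_1$ with $(z_0,0),(z_1,1)\notin Z$. For $v\in\R^{n-1}$ put
\[ c_v(s)=(1-s)z_0+sz_1+s(1-s)v .\]
The graph of $c_v$ over $[0,1]$ meets $Z$ only if $v$ lies in the image of $Z\cap\{0<s<1\}$ under the map $(z,s)\mapsto(z-c_0(s))/(s(1-s))$. This image has measure zero, since $Z$ is thin. Choose $v$ outside it, and let $\Gamma$ be the graph. The shear $(z,s)\mapsto(z-c_v(s),s)$ preserves both planes, so we may assume $\Gamma=\{0\}\times[0,1]$.

The sets $B_\delta=\{|z|<\delta,\ -\delta<s<1+\delta\}$ are finger charts and form a neighborhood basis of $\Gamma$. Let $\mu(s)$ vanish on $[0,1]$ and have the sign of $s$ elsewhere. The vector field $-z\partial_z-\mu(s)\partial_s$ is tangent to both planes. Cut it off outside a large box. Flowing for a long time gives $\rho$ which carries the support of the isotopy of $e$ into $B_\delta$. Then $e'=e^\rho$ is as required, because $e'\phi=\rho\,(\rho^{-1})^e\,e\phi$.
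\end{proof}

\begin{lem}\label{avoid} Suppose $u$ is a finger sequence at $\phi$ in $O$, and $Z$ is sparse at $\phi$. Then there is a finger sequence $u'$ at $\phi$ in $O$ with $u'\phi\approx_Ou\phi$, whose charts have compact closures in $O-Z$.
\end{lem}

\begin{proof}
Replace $e_1$ by $e_1'$ from Lemma \ref{thin}, with the closure of its chart in $O-Z$. Transport the remaining moves from $e_1\phi$ to $e_1'\phi$. Since $e'_1=\id$ near $Z$, the set $Z$ is sparse at $e'_1\phi$. Now use induction on the length.
\end{proof}

\subsection{Reordering a generic isotopy}

\begin{lem}\label{generic} Suppose $\phi,\psi$ are transverse positions, and $\psi\phi^{-1}$ is the time-one map of an isotopy with compact support in an open set $O\subset M-C$. Then $\phi$ is joined to $\psi$ by a finite chain of transverse positions in which each step $\phi',\phi''$ has one of the following types:
\begin{enumerate}
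\item[$(0)$] $\phi'\approx_O\phi''$;
\item[$(+)$] $\phi''=e\phi'$ for a finger move $e$ at $\phi'$ in $O$;
\item[$(-)$] $\phi'=e\phi''$ for a finger move $e$ at $\phi''$ in $O$.
\end{enumerate}
If $p+q=n-1$, type $(+)$ is not needed.
\end{lem}

\begin{proof}
Let $\phi_t$ be the path from $\phi$ to $\psi$. Put it in general position, keeping its ends fixed and its support compact in $O$. By Setting \ref{XY}(iii), all $\phi_t$ are then admissible. The map $(x,t)\mapsto\phi_t(x)$ on $X^\circ\times[0,1]$ is transverse to $Y^\circ$, so the preimage of $Y^\circ$ is a manifold of dimension $d=p+q-n+1\in\{0,1\}$. On this preimage $t$ is a Morse function with finitely many critical points, which have distinct values. The position $\phi_t$ is transverse except at these values.

(Step 1) A path of transverse positions gives a step of type $(0)$. Let $\Phi_t$ be the generating vector field of the path. There is a vector field $V_t$, with compact support in $O$, such that
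\begin{itemize}
\item $V_t$ is tangent to $Y^\circ$ and vanishes near $Y_0$;
\item $\Phi_t-V_t$ is tangent to $\phi_t(X^\circ)$ and vanishes near $\phi_t(X_0)$.
\end{itemize}
Such fields exist locally in space and time by transversality, and they patch by a partition of unity. If $g_t$ is the flow of $V_t$ from the initial time $t_1$, then $g_t^{-1}\phi_t\phi_{t_1}^{-1}$ preserves $\phi_{t_1}(X)$ and is stationary near $\phi_{t_1}(X_0)$.

(Step 2) Consider a critical time $t_0$. At the exceptional point, the tangent spaces of $\phi_{t_0}(X)$ and $Y$ span a hyperplane. So there are coordinates
\[ (a,b,v,s)\in\R^{p-d}\times\R^{q-d}\times\R^d\times\R \]
in which $Y=\{a=0,\ s=0\}$ and $\phi_t(X)$ is a graph over $(a,v)$. After a $t$-dependent shear of $b$,
\[ \phi_t(X)=\{b=0,\ s=\zeta_t(a,v)\}.\]
At the exceptional point $\zeta=0$ and $\partial_t\zeta\ne0$. If $d=1$, then also $\partial_v\zeta=0$ and $\partial_v^2\zeta\ne0$. Changing the sign of $s$ and the direction of time if necessary, we may assume that, locally,
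\[ \zeta_{t_0}(0,v)>0\ \text{ for } v\ne0,\qquad \zeta_t(0,v)>0\ \text{ for } t<t_0.\]
If $d=0$, this can be arranged for either direction of time.

Let $B_t\subset O$ be a small coordinate box, with $s$-range $(-\delta,\delta)$, on which $|\zeta_t|<\delta/2$. Take a bump function $\chi\ge0$ which equals $1$ near the exceptional point and is supported in all $B_t$ with $t$ near $t_0$. Let $e^\tau$ be the flow of $\chi\partial_s$. Fix $\kappa>\sup|\partial_t\zeta|$, put $t_\pm=t_0\pm\e$, and define
\[ \psi_t=e^{\kappa(t-t_-)}\phi_t\qquad(t_-\le t\le t_+).\]
In $B_t$ we have $\psi_t(X)=\{b=0,\ s=\tilde\zeta_t(a,v)\}$ with $\tilde\zeta_t\ge\zeta_t$. For small $\e$ we have $\tilde\zeta_t(0,v)>0$ throughout. Indeed, near $v=0$ we have $\tilde\zeta_t\ge\zeta_{t_-}$, and elsewhere $\zeta_t(0,v)>0$ by continuity. So all $\psi_t$ are transverse, and $\phi_{t_-}\approx_O\psi_{t_+}$ by Step 1.

The box $B_{t_+}$ is a finger chart at $\psi_{t_+}$. To see this, choose a smooth function $\mu(a,v)$ with $-\delta<\mu<\tilde\zeta_{t_+}$ and $\mu(0,v)=0$. Identify each $s$-interval with $\R$ so that $\mu$ goes to $0$ and $\tilde\zeta_{t_+}$ goes to $1$, and rescale the other coordinates.

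Thus $\phi_{t_+}=e^{-2\kappa\e}\psi_{t_+}$ arises from $\psi_{t_+}$ by a finger move. According to the direction of time, this is a step of type $(+)$ or $(-)$. If $d=0$, we always choose the latter.
\end{proof}

\begin{lem}\label{first} Under the hypotheses of Lemma \ref{generic}, there are finger sequences $u$ at $\phi$ and $w$ at $\psi$, both in $O$, with $u\phi\approx_Ow\psi$. If $p+q=n-1$, then $u$ can be taken empty.
\end{lem}

\begin{proof}
We argue by induction along the chain. Suppose $u\phi\approx_Ow\phi'$, and let $\phi''$ be the next position. For type $(0)$, transport $w$ to $\phi''$. For type $(-)$, put $e$ at the beginning of $w$.

For type $(+)$, let $\Gamma$ be the arc given by Lemma \ref{thin} for $e$, with $Z=\emptyset$. Since $n\ge3$ and $p,q\ge1$, the arc $\Gamma$ is thin and is sparse at $\phi'$. By Lemma \ref{avoid}, we may assume that the closures of the charts of $w$ miss $\Gamma$. Choose $e'$ with $e'\phi'\approx_O\phi''$ whose chart is disjoint from all these charts.

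Then $e'$ is a finger move at $w\phi'$, and $w$ is a finger sequence at $e'\phi'$. Moreover $e'w\phi'=we'\phi'$. Transport $e'$ from $w\phi'$ to $u\phi$ and append it to $u$. Transport $w$ from $e'\phi'$ to $\phi''$. The resulting positions are equivalent.
\end{proof}

\subsection{Proof of Proposition \ref{main}}

The set $f(X)\cap Y$ misses $Z$, and $f$ is transverse near $C$. So we can make $f$ transverse by multiplying it on the left by a small element of $G^\infty_{Z\cup C}$. This changes neither the hypotheses nor the conclusion. We claim that
\begin{equation}\label{claim}
 wf\approx u\quad\text{for some } w\in G^\infty_{Z\cup C},\ u\in G^\infty_{Z'\cup C},
\end{equation}
with $u=\id$ if $p+q=n-1$.

(Step 1) In the compact support case, apply Lemma \ref{first} to $\id$ and $f$ in $M-C$. Then apply Lemma \ref{avoid} to $u$ with $Z'$, and to $w$ with $Z$. This proves \eqref{claim}.

(Step 2) In the other case, we first arrange that $Z$ is sparse at $\id$. The closed set $Z\cap X$ misses $Y\cup C$. So a generic small $\e\in G^\infty_{Y\cup C}$, supported near $Z\cap X$, moves a countable dense subset of $X$ off $Z$. Replace $(f,Z)$ by $(\e^{-1}f,\e^{-1}(Z))$. The hypotheses persist. The proposition for the new pair implies it for the old one, since $\e axuy=a^\e(\e x)uy$.

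Write $f=f'f''$ as in Lemma \ref{split}(1). Off the support of the isotopy for $f''$, the set $f''(X)$ coincides with $X$. Off that for $f'$, it coincides with $f(X)$. Hence we can replace $(f',f'')$ by $(f'\eta^{-1},\eta f'')$, with $\eta$ generic and supported in $(\bigcup O'_j)\cap(\bigcup O''_j)$, so that $f''$ is transverse and $Z$ is sparse at $f''$.

Apply Lemmas \ref{first} and \ref{avoid} in each $O''_j$ separately, and multiply the results. We get $u_1\in G^\infty_{Z'\cup C}$ and $w_1\in G^\infty_{Z\cup C}$ with
\[ u_1\approx\psi:=w_1f''.\]

Now $w_1f=(f')^{w_1}\psi$, and $(f')^{w_1}$ is supported in the sets $O_j:=w_1(O_j')$. The set $w_1f(X)\cap Y$ misses $Z$, because $w_1f(X)\cap Z=f(X)\cap Z$. So there is $\eta'\in G^\infty(\bigcup O_j-Z)$ such that $\tilde f=\eta'w_1f$ is transverse. The set $Z$ is sparse at $\tilde f$.

Apply Lemma \ref{first} in each $O_j$ to $\psi$ and the position that agrees with $\tilde f$ over $O_j$ and with $\psi$ elsewhere. Multiplying the results gives $u_2\psi\approx w_2\tilde f$. By Lemma \ref{avoid} we may assume $w_2\in G^\infty_{Z\cup C}$.

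Transport the sequences that make up $u_2$ from $\psi$ to $u_1$. They then lie in the images of the $O_j$ under one diffeomorphism, and these images are again disjoint, relatively compact and locally finite. The set $Z'$ is sparse at $u_1$. Applying Lemma \ref{avoid} in each image gives $u_2'\in G^\infty_{Z'\cup C}$ with $u_2'u_1\approx u_2\psi$. Thus \eqref{claim} holds with $u=u_2'u_1$ and $w=w_2\eta'w_1$.

(Step 3) By \eqref{claim}, $wf=guh$. Here $g$ comes from an isotopy that preserves $Y$ and is stationary near $Y_0\cup C$, and $h$ comes from one that preserves $X$ and is stationary near $X_0\cup C$.

The support of the first isotopy meets $Y$ in a discrete union of compact sets, one in each open $q$-simplex. These sets are invariant under the isotopy and miss $Z$. Cut off the generating vector field outside small disjoint compact neighborhoods of them. We obtain an isotopy which agrees with the given one near $Y$ and is supported off $Z\cup C$. Hence $g=g_1x$ with $g_1\in G^\infty_{Z\cup C}$ and $x\in G^\infty_{Y\cup C}$.

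Since $X^\circ$ misses $f^{-1}(Z)$, the same argument applied to $h^{-1}$ gives $h=yh_1$ with $y\in G^\infty_{X\cup C}$ and $h_1^{\,f}\in G^\infty_{Z\cup C}$. From $wfh_1^{-1}=g_1xuy$ we get
\[ f=\big(h_1^{\,f}\,w^{-1}g_1\big)\,x\,u\,y .\]
This proves the proposition. \qed

\section{Uniform perfectness}

We work in Setting \ref{skel}.

\begin{thm}\label{fact3} Each $f\in G$ is conjugate to a product $bxy$ with
\[ b\in G_{Q'},\qquad x\in G_{Q_*},\qquad y\in G_P .\]
Here $(K',Q')$ and $(K,Q_*)$ are dual pairs, $L\subset Q_*$, and each $m$-simplex of $Q'$ meets both $P$ and $Q_*$.
\end{thm}

Theorem III follows by conjugating the three factors. For this, note that a $C^r$ conjugate of an element of $G_{Q'}$ lies in $G_{\theta(Q')}$ for a smooth diffeomorphism $\theta$: approximate the conjugating map closely by a smooth one. Theorem I follows from Theorem \ref{fact3} and Proposition \ref{three}. The rest of this section proves Theorem \ref{fact3}.

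\subsection{Smoothing, and the choice of a third skeleton}

Let $D_0$ be a discrete union of small balls about the points of $P\cap Q$. Apply Fact \ref{facts}(2) to the cover $M-P$, $\Int D_0$, $M-Q$. We get $f=\bar f\hat y\hat b\hat x$ with $\bar f\in G^\infty$, $\hat y\in G_P$, $\hat b\in G(\Int D_0)$ and $\hat x\in G_Q$. Hence
\begin{equation}\label{smooth}
 f\sim\hat b\,\hat x\,\bar f\,\hat y .
\end{equation}
The cover does not depend on $\bar f$, so we may take $\bar f$ in general position. If $n$ is odd, this means $\bar f(P)\cap Q=\emptyset$, and we put $T=\emptyset$. If $n$ is even, it means that $\bar f(K)\cap Q=\bar f(P)\cap Q_1=\emptyset$ and that $\bar f(P)$ is transverse to $Q$. In this case we put
\[ T=Q_1\cup\bar f(K)\cup(P\cap Q)\cup\bar f(P\cap Q)\cup(Q\cap\bar f(P)).\]
In both cases $T$ is closed and has dimension at most $m-1$.

Choose a smooth diffeomorphism $\theta$ of $M$, not necessarily with compact support, such that $(K',Q')=\theta(K,Q)$ satisfies:
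\begin{enumerate}
\item[(a)] $Q'\cap D_0=\emptyset$, and each $m$-simplex of $Q'$ meets both $P$ and $Q$;
\item[(b)] $Q'$ misses $\hat x(T)$, and its intersections with $P$, $Q$ and $\hat x\bar f(P)$ are countable.
\end{enumerate}
To do so, use Fact \ref{facts}(3) to move $Q$ off $D_0$. Use it again to make each $m$-simplex pass through a nearby point of $P$ and a nearby point of $Q$, both chosen outside $D_0\cup\hat x(T)$. Then apply general position, keeping this discrete set of points fixed.

Put $Z=\hat x^{-1}(Q')$. This set is thin and misses $T$. The sets $Z\cap Q=Q'\cap Q$ and $Z\cap\bar f(P)$ are closed and countable. Let $P_0$ be the union of the $(m-1)$-skeleton of $P$ and $P\cap\bar f^{-1}(Z)$. Let $Q_0$ be the union of the simplicial $(m-1)$-skeleton of $Q$ and $Q\cap Z$.

It suffices to prove that
\begin{equation}\label{goal}
 \bar f=a\,\bar x\,u\,\bar y,\qquad a\in G_Z,\quad \bar x\in G_Q,\quad u\in G^\infty_{Q'\cup K\cup L},\quad \bar y\in G_P .
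\end{equation}
Indeed, \eqref{smooth} then gives
\[ f\sim\big(\hat b\,a^{\hat x}u\big)\cdot\big(u^{-1}\hat x\bar xu\big)\cdot(\bar y\hat y).\]
The three factors lie in $G_{Q'}$, $G_{Q_*}$ and $G_P$, where $Q_*=u^{-1}(Q)$. Since $u$ fixes $Q'\cup K\cup L$, the pair $(K,Q_*)$ is dual, $L\subset Q_*$, and $Q'\cap Q_*=Q'\cap Q$.

\subsection{Odd-dimensional case}

Apply Proposition \ref{main} to $\bar f$ and $Z$, with $(X,X_0)=(P,P_0)$, $(Y,Y_0)=(Q,Q_0)$ and $C=Z'=\emptyset$. Since $p+q=n-1$, we obtain \eqref{goal} with $u=\id$.

\subsection{Even-dimensional case}

Here $m\ge2$. We apply Proposition \ref{main} three times, with the following data. A superscript in parentheses denotes a skeleton.
\[
\begin{array}{c|cccccc}
\text{Step} & X & X_0 & Y & Y_0 & C & p+q\\ \hline
1 & K & K^{(m-2)} & Q & Q_0 & \emptyset & n-1\\
2 & P & P_0 & Q_1 & Q_1^{(m-2)} & K & n-1\\
3 & P & P_0 & Q & Q_0 & K\cup Q_1 & n
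\end{array}
\]
Conditions (i)--(iii) of Setting \ref{XY} hold in each row. In the last row, (iii) reads $m\le2m-2$. Condition (iv) holds in the first two rows because $K\cap Q=P\cap Q_1=\emptyset$. In the last row it holds because, in addition, $P$ is transverse to $Q$, and $Z$ misses $P\cap Q$ and $\bar f(P\cap Q)$. In Steps 1 and 2 we take $Z'=\emptyset$.

(Step 1) The thin set $Z\cup Q_1$ misses $\bar f(K)$ and meets $Q$ inside $Q_0$. Also $\bar f(K)\cap Q=\emptyset$. Proposition \ref{main} gives
\[ \bar f=a_1x_1f_2,\qquad a_1\in G^\infty_{Z\cup Q_1},\quad x_1\in G^\infty_Q,\quad f_2\in G^\infty_K .\]
Put $Z_2=x_1^{-1}(Z)$. Then
\[ Z_2\cap Q=Z\cap Q,\qquad f_2^{-1}(Z_2)=\bar f^{-1}(Z),\qquad f_2^{-1}(Q_1)=\bar f^{-1}(Q_1).\]
Hence $Z_2$ misses $K\cup Q_1$, and $f_2(P)$ misses $Q_1$. Moreover
\begin{equation}\label{meet}
 f_2(P)\cap Z_2=f_2\big(P\cap\bar f^{-1}(Z)\big)=x_1^{-1}\big(\bar f(P)\cap Z\big).
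\end{equation}
This set is disjoint from $Q$, because $Z$ misses $Q\cap\bar f(P)$.

(Step 2) These relations are the hypotheses of Proposition \ref{main} for $f_2$ and $Z_2$ in the second row. So
\[ f_2=a_2f_3y_2,\qquad a_2\in G^\infty_{Z_2},\quad f_3\in G^\infty_{K\cup Q_1},\quad y_2\in G^\infty_P .\]

(Step 3) Since $a_2$ fixes $Z_2$ and $y_2$ fixes $P$, the set $f_3(P)\cap Z_2$ equals the set \eqref{meet}, and it equals $f_3(P_0-K)$. It misses $Q$, and $f_3$ fixes $K\cup Q_1$. Therefore $f_3$ is admissible for the third row, and $Z_2\cap f_3(P)\subset f_3(P_0)$. By (b) we may take $Z'=Q'$. Proposition \ref{main} gives
\[ f_3=a_3x_3uy_3,\qquad a_3\in G^\infty_{Z_2},\quad x_3\in G^\infty_Q,\quad u\in G^\infty_{Q'\cup K\cup Q_1},\quad y_3\in G^\infty_P .\]

Combining the three steps,
\[ \bar f=\big(a_1(a_2a_3)^{x_1}\big)\,(x_1x_3)\,u\,(y_3y_2).\]
This is \eqref{goal}, since $x_1(Z_2)=Z$ and $L\subset Q_1$. The proofs of Theorem \ref{fact3} and of Theorems I and III are complete. \qed

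\section{Conjugation-generated norm and boundedness}

For $f\in G$, let $clb(f)$ be the least number of factors in an expression of $f$ as a product of commutators $[a,b]$, where $a,b\in G(\Int D)$ for some discrete union of balls $D$. In the compact support case the unions are taken finite. These are the norms $clb^d$ and $clb^f$ of \cite{FRY}. Let $\nu_g(f)$ be the least number of conjugates of $g^{\pm1}$ whose product is $f$. We use the following comparison, which goes back to \cite{BIP,T2}.

\begin{lem}[{\cite[Lemma 6.2]{FRY}}]\label{nu} The inequality $\nu_g\le4\,clb$ holds on $G$ in each of the following cases.
\begin{enumerate}
\item $G=\Diff^r_c(M)_0$ and $g\in G-\{\id\}$.
\item $G=\Diff^r(M)_0$, and for some exhaustion of $M$ by compact $n$-submanifolds $M_i$, the element $g\in G$ differs from the identity on each component of each $M_i-\Int M_{i-1}$.
\end{enumerate}
\end{lem}

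\begin{proof}[Proof of Theorem II]
(1), (2) Thicken the handles of a triangulation slightly and group them by index. This covers $M$ by the interiors of $n+1$ discrete unions of balls. By Fact \ref{facts}(2), and Theorem I applied inside each ball, every small element of $G$ has $clb\le2(n+1)$.

In Lemma \ref{one}, the commutator $[\phi,h]$ is the product of $\phi$ and a conjugate of $\phi^{-1}$. By part (3) of that lemma, $clb(\xi)\le1+4(n+1)$. Theorem \ref{fact3} now gives
\[ clb(f)\le12n+15\qquad\text{for all } f\in G .\]
By Lemma \ref{nu}, $\nu_g\le48n+60$ for the elements $g$ described there. This proves (1). Elements $g$ as in Lemma \ref{nu}(2) exist, and every conjugation-invariant norm satisfies $\|f\|\le\nu_g(f)\,\|g\|$. This proves (2).

(3) By Fact \ref{facts}(2), a small element has $\frag\le\beta(M)$. A finite disjoint union of balls lies in the interior of a single ball. So Lemma \ref{one} gives $\frag(\xi)\le2\beta(M)+1$, and Theorem \ref{fact3} gives the upper bound.

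For the lower bound, let $f$ be the time-one map of the gradient flow of a Morse function. Its fixed point set is finite. If $f$ is a product of $l$ diffeomorphisms supported in balls, then these closed balls cover a dense subset of $M$, and hence all of $M$. Enlarging them slightly shows that $l\ge\beta(M)$.
\end{proof}

Finally, taking $g$ supported in a ball shows that $\nu(\Diff^r(M)_0)\ge\beta(M)$ for closed $M$. Since $\beta(M)$ exceeds the cup length of $M$, the $n$-torus has $\nu\ge n+1$. Thus the bound in Theorem II(1) has the optimal order of growth.

\end{document}
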